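# The smoothed complexity of local Max-3-SAT and of congestion games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the smoothed running time of FLIP for Max-3-SAT with $n$ variables is $2^{\Theta(\sqrt n)}$. The lower bound holds for every pivot rule and for independent uniform weights. This answers a question of Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang. The same lower bound holds for better-response dynamics in congestion games, even on acyclic networks with affine latencies. The proofs develop the subset-sum idea of Michel and Scott.

We then show that the search problems themselves are easy. Under Gaussian, uniform or any other unimodal noise, a different algorithm finds an exact local optimum of any local search problem with a linear objective in smoothed polynomial time. This covers pure Nash equilibria of congestion games and local Max-Cut on arbitrary graphs.

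## 1. Introduction

### The model

An instance of a *linear local search problem* has a finite solution set $\mathcal X$, a given solution $x_0$, a neighbourhood for each solution, and a feature map $f:\mathcal X\to\{0,\dots,M\}^m$. None of these depends on the weights $w\in\mathbb R^m$. The cost of $x$ is $w\cdot f(x)$. A move to a neighbour is *improving* if it strictly lowers the cost, and a *local optimum* is a solution with no improving move.

In the smoothed model the weights are independent, with densities bounded by $\phi$. As usual, the running time of local search is measured from the worst initial solution, and arithmetic on weights has unit cost.

**Max-$d$-SAT.** Clauses have at most $d$ literals, $f$ indicates the violated clauses, and a move flips one variable. Local search is called FLIP.

**Congestion games.** Each player chooses one of her allowed sets of resources. She pays $c_r(\ell_r)$ for each chosen resource $r$, where $\ell_r$ is its number of users. In a *network* game, resources are edges and strategies are the paths from the player's source to her sink. A deviation changes the player's cost by exactly the change in Rosenthal's potential $\sum_r\sum_{j\le\ell_r}c_r(j)$ [17]. So pure Nash equilibria are local optima, and better-response dynamics is local search.

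Following [11], the weights of a game are one of the following:

- the values $c_r(j)$ (*table model*);
- the nonnegative jumps of $c_r$ (*step model*);
- the nonnegative coefficients of a polynomial $c_r$ of fixed degree (*polynomial model*).

In each case the potential is linear in the weights, and $M$ is polynomially bounded.

### Previous results

For Max-Cut, Etscheid and Röglin [8] proved that FLIP takes $\phi n^{O(\log n)}$ steps. Chen et al. [5] improved this to $\phi n^{O(\sqrt{\log n})}$ with high probability, and extended it to Boolean constraints of arity two. To my knowledge, no faster algorithm of any kind was known on arbitrary graphs. Polynomial bounds are known for complete graphs [1] and for graphs of logarithmic degree [7]. Boodaghians, Kulkarni and Mehta [3] proved a quasi-polynomial bound for network coordination games with a constant number of strategies.

Chen et al. [5] asked whether a result like theirs holds for Max-3-SAT. They also asked whether the smoothed complexity of local Max-CSP is polynomial, or whether some instances and distributions force superpolynomial behaviour. The Max-3-SAT question was raised again in [6]. A polynomial bound is known when each variable occurs in boundedly many clauses [11].

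Finding a pure equilibrium of a congestion game is PLS-complete [9]. Giannakopoulos, Grosz and Melissourgos [11] proved smoothed polynomial convergence for restricted games, such as those where a deviation changes boundedly many resources. For general games, Giannakopoulos [10] gave a smoothed FPTAS for *approximate* equilibria. The exact problem remained open.

Michel and Scott [14] proved that for Max-Cut with moves of up to three vertices, *some* execution can take $2^{\Omega(\sqrt n)}$ steps under random weights. As they note, the greedy pivot rule avoids their long executions.

### New results

**Theorem 1 (every pivot rule is slow).** For all large $n$, each class below contains an instance with at most $n$ variables or players that has the following property. With probability $1-2^{-\Omega(\sqrt n)}$, there is a solution from which every improving sequence ending in a local optimum has length $2^{\Omega(\sqrt n)}$.

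- **(a)** Max-3-SAT with $O(n)$ distinct clauses and independent weights uniform on $[0,1]$.
- **(b)** Congestion games with $O(n)$ resources, two strategies per player, at most three players per resource, and $\phi=8$. This holds in the table and step models, and for polynomials of any fixed degree at least $2$.
- **(c)** Network congestion games on acyclic graphs with $O(n)$ edges and $\phi=8$. This holds in the table and step models, and for polynomials of any fixed degree at least $1$.

**Theorem 2 (the exponent is tight).** Fix $d$ and $S$. Consider Max-$d$-SAT with $n$ variables, or a table-model congestion game with $n$ players and at most $S$ strategies each. If the $m$ weights lie in $[0,1]$, the longest improving sequence has expected length at most $\phi m\,2^{O(\sqrt n)}$.

For the third theorem, assume that $m$ and $M$ are polynomial in the instance size $N$. As in the definition of PLS, assume a polynomial-time routine $\mathrm{Improve}(w,x)$ that returns a strictly better neighbour if one exists, and returns $x$ otherwise. Neighbourhoods may be exponentially large. If the weights are nonnegative, the routine need only accept nonnegative vectors.

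**Theorem 3 (local optima are easy to find).** Let the weights be independent, with densities at most $\phi$ and $\mathbb E|w_i|\le1$. Suppose that either

- **(i)** the densities are unimodal, and otherwise unknown to the algorithm; or
- **(ii)** the densities are arbitrary, and the algorithm can draw samples from them.

Then there is a randomized algorithm whose output is always an exact local optimum and which, for every $\delta\in(0,1)$, halts within time $\mathrm{poly}(N,\phi,1/\delta)$ with probability at least $1-\delta$.

This tail bound is the notion of polynomial smoothed complexity used by Beier and Vöcking [2]. Case (i) includes adversarial weights perturbed by Gaussian or uniform noise, and all the instances of Theorem 1.

Theorem 3 applies to local Max-SAT, to local Max-Cut on every graph, and to network coordination games with any number of strategies. It applies to congestion games in all three cost models; for network games, Improve is a shortest-path computation. In contrast, mixed equilibria of two-player games have no smoothed polynomial algorithm unless PPAD has randomized polynomial algorithms [4].

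### Ideas

The key idea of Michel and Scott is that subset sums of random weights approximate any target exponentially well. One part of a solution can therefore tune the objective seen by another part. They tune linear terms, and then choose a bad sequence of moves.

We also tune the interactions between variables, and we lock the tuning variables so that no improving move can change them. The random instance then contains a copy of a worst-case instance that local search cannot leave.

Such a trap relies on near-ties, which suggests the algorithm. We let the weights follow a random walk that ends at the input, and run local search along the way. Near-ties then yield steady progress. Total progress is bounded, so near-ties must be rare.

## 2. Calibration

### A worst-case instance

We use Theorem 2.1 of Michel and Scott [14]. For every $k\ge1$ it gives a graph $G=(V,E)$ with $8k+4$ vertices, maximum degree at most four, and integer weights of modulus at most $2\cdot8^{k+1}$. It also gives a cut $x^*$ from which the unique improving flip sequence ending in a local maximum cut has length $\Omega(3^k)$.

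Two further properties can be read off their construction.

- $G$ is bipartite. Colour their vertex $v_{i,j}$ by the parity of $j$; the other two vertices form a pendant path.
- No flip has zero gain. At each vertex, either one edge outweighs all the others together, or the incident weights have odd sum after division by a common power of $8$.

For $I\in V\cup E$, write $x_I=x_u$ if $I=u$, and $x_I=x_ux_v$ if $I=uv$. Dividing the negated cut value by $8^{k+2}$ gives
$$Q(x)=\sum_{I\in V\cup E}q_Ix_I,\qquad x\in\{0,1\}^V,\quad |q_I|\le1 .$$
Each flip changes $Q$ by an amount whose modulus lies in $[8^{-k-2},1]$.

Put $\varepsilon=8^{-k-3}$. Call a function $\text{const}+\sum_I\theta_Ix_I$ *calibrated* if $|\theta_I-q_I|\le\varepsilon$ for all $I$. A flip affects at most five terms, and $5\varepsilon<8^{-k-2}$. This gives the following.

**Lemma 4.** A calibrated function has the same improving flips as $Q$, and every flip changes it by less than $2$ in modulus. In particular, reaching a local minimum from $x^*$ takes $\Omega(3^k)$ improving flips.

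### Subset sums

Lueker [13] proved that there is $c_0>0$ with the following property. Take $p$ independent uniform variables on $[-1,1]$, with $p$ large. With probability at least $1-2^{-c_0p}$, every $t\in[-\frac12,\frac12]$ is within $2^{-c_0p}$ of one of their subset sums.

Call a bounded random variable *spread* if its law dominates a positive multiple of the uniform law on some interval $[-a,a]$ with $a>0$.

**Lemma 5.** If $Z$ is spread, there is $\kappa>0$ such that the following holds for large $L$. With probability at least $1-2^{-\kappa L}$, every $t\in[-\kappa L,\kappa L]$ is within $2^{-\kappa L}$ of a subset sum of $L$ independent copies of $Z$.

*Proof.* The law of $Z$ is a mixture with one component uniform on $[-a,a]$. By a Chernoff bound, with probability $1-2^{-\Omega(L)}$ at least $2p$ copies come from this component, where $p=\Omega(L)$. Condition on which copies these are.

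With probability $1-2^{-\Omega(L)}$, the first $p$ of them include at least $p/10$ in each of $[a/4,a/2]$ and $[-a/2,-a/4]$. Adding these one at a time brings us within $a/2$ of any target with $|t|\le ap/40$. Lueker's theorem, applied to the next $p$ copies, approximates the remainder. ∎

### Switches

All three constructions have a *main* variable $x_u$ for each $u\in V$. Each $I\in V\cup E$ has $L_I$ gadgets called *switches*, with settings $s_{I,l}\in\{0,1\}$. We take $L_I=L:=Ck$ for edges and $L_I=L':=C'L$ for vertices, where $C$ and $C'$ are even constants. There are $O(k^2)$ switches in total.

**Lemma 6.** Suppose that for each setting $s$, the cost as a function of the main variables is
$$\mathrm{const}+\sum_{I\in V\cup E}\Big(D_I+R_I+\sum_{l=1}^{L_I}s_{I,l}Z_{I,l}\Big)x_I,\tag{1}$$
where:

1. For each $I$, the $Z_{I,l}$ are independent copies of a spread variable. There is one law for edges and one for vertices.
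2. $D_I$ does not depend on $s$, and is a sum of $L_I$ independent bounded variables of mean zero.
3. $R_I=0$ for edges. For vertices, $R_I$ depends only on the weights and the edge switches, and $|R_I|\le A(k+L)$.

Assume that the laws in 1, the bounds in 2 and the constant $A$ do not depend on $k,C,C'$. If $C$ and then $C'$ are large enough, then with probability $1-2^{-\Omega(k)}$ some setting makes (1) calibrated.

*Proof.* Take $\kappa$ valid in Lemma 5 for both laws. Choose $C$ so that $2^{-\kappa L}\le\varepsilon$ and $1\le\kappa L/2$. Choose $C'$ so that $1+A(k+L)\le\kappa L'/2$.

By Hoeffding's inequality and a union bound, with probability $1-2^{-\Omega(k)}$ every $I$ satisfies both $|D_I|\le\kappa L_I/2$ and the conclusion of Lemma 5. Every target $q_I-D_I-R_I$ then has modulus at most $\kappa L_I$.

First set the edge switches to approximate their targets. This fixes all the $R_I$. Then set the vertex switches. Lemma 5 covers all targets at once, so it does not matter that the targets depend on the $Z_{I,l}$. ∎

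## 3. Proof of Theorem 1

For each construction we check two things:

- the cost has the form (1);
- for every setting and every $x$, the only possible improving moves are flips of main variables.

Start from a calibrating setting and $x=x^*$. By Lemmas 4 and 6, every pivot rule then needs $\Omega(3^k)$ moves. Each construction has $O(k^2)$ variables and clauses, or players and resources, so we may take $k=\Theta(\sqrt n)$.

### (a) Max-3-SAT

Write $\bar x=1-x$, and identify a clause with the product of literals that indicates its violation. Fix an orientation of each edge $uv$. A switch has two new variables $y,z$ and three clauses:

| | weight $U$ | weight $U'$ | weight $W$ |
|---|---|---|---|
| switch for edge $uv$ | $y\,x_u\,x_v$ | $y\,x_u\,\bar x_v$ | $\bar y\,z$ |
| switch for vertex $u$ | $y\,x_u$ | $y\,\bar x_u$ | $\bar y\,z$ |

Call the switch *usable* if $W>\max(U,U')$. Setting $s$ means $y=z=s$ if it is usable, and $y=z=0$ otherwise.

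An edge switch contributes $y\big((U-U')x_ux_v+U'x_u\big)$ to the cost. A vertex switch contributes $y\big((U-U')x_u+U'\big)$. So (1) holds with
$$Z=(U-U')\,\mathbf 1[\text{usable}],\qquad D_I=0,\qquad 0\le R_u\le4L.$$
The event $U,U'<\frac12<W$ alone gives $Z$ density at least $\frac18$ on $[-\frac14,\frac14]$. Hence $Z$ is spread.

If $y=z=0$, all three clauses are satisfied, so flipping $y$ or $z$ cannot improve. If $y=z=1$, flipping $z$ leaves the cost unchanged, while flipping $y$ costs $W$ and saves at most $\max(U,U')<W$. Thus only main variables move. ∎

*Remark.* Consider the fixed assignment with $x=x^*$ and $(y,z)=(0,1)$ in every switch. One improving flip per switch reaches any desired setting. So the trap is also reachable from an assignment that does not depend on the weights.

### Cost functions for (b) and (c)

Every resource gets an independent cost function $c$ from the same distribution:

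- *Table model:* $c(j)$ is uniform on $[\frac{2j-1}8,\frac{2j}8]$ for $j\le4$, and on $[\frac78,1]$ for $j>4$.
- *Step model:* there is a jump at every load, uniform on $[\frac78,1]$.
- *Polynomial model:* every coefficient is uniform on $[\frac78,1]$.

In each case $\phi=8$. There is a constant $B$ such that, with $\eta=\frac18$, any two possible cost functions $c,c'$ satisfy
$$\eta\le c(j)\le B\quad(j\le4),\qquad c'(j')\ge c(j)+\eta\quad(j\le2,\ j<j'\le4).\tag{2}$$
For polynomials of degree $p\ge1$, this holds because $1+j+\dots+j^p$ grows by a factor of at least $\frac43$ from $j=1$ to $2$ and from $j=2$ to $3$.

Put
$$\alpha=c(1),\qquad\beta=c(2)-c(1),\qquad\gamma=c(3)-2c(2)+c(1).$$
If $a,b,y\in\{0,1\}$ indicate which of three players use a resource, its contribution to the potential is
$$\alpha(a+b+y)+\beta(ab+ay+by)+\gamma\,aby.\tag{3}$$

Each of $\alpha,\beta,\gamma$ is a nonzero linear combination of independent uniform variables, except that $\gamma=0$ for affine costs. The difference of two independent copies of such a combination is bounded and has a symmetric unimodal density. It is therefore spread.

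### (b) Two strategies per player

Each player is a Boolean variable. We describe a resource by a list of literals: a player uses it exactly when her literal is true.

A switch has two new players $y,z$, and setting $s$ means $y=z=s$. Its resources are:

- $(y,x_u,x_v)$ and $(y,x_u,\bar x_v)$, if it belongs to an edge $uv$;
- $(y,x_u)$ and $(y,\bar x_u)$, if it belongs to a vertex $u$;
- in both cases, $h$ *locks* $(y,\bar z)$ and $h$ locks $(\bar y,z)$, where $h>2B/\eta$ is a constant.

Let primes refer to the second resource of a pair. By (3), an edge switch adds $(\beta-\beta')+s(\gamma-\gamma')$ to the coefficient of $x_ux_v$, and adds $O(1)$ to those of $x_u$ and $x_v$. A vertex switch adds $(\alpha-\alpha')+s(\beta-\beta')$ to the coefficient of $x_u$. So the potential has the form (1).

When $y=z$, each of these two players uses $h$ locks at load $1$. After deviating she would use $h$ locks at load $2$. By (2) this costs her at least $h\eta$, and she saves at most $2B$ elsewhere. Thus only main players move. ∎

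### (c) Networks

Affine costs have no cubic term in (3). A switch will instead control which edges the main players use.

**The switch.** Fix integer constants $h\ge(2B+2)/\eta$ and $h'>(h+2)B/\eta$. A switch has an entry and an exit, joined by two internally disjoint directed *branches*, numbered $0$ and $1$. Each branch has $h+2$ edges, and its middle $h$ edges form its *core*.

The switch also has a private source $\sigma$ and private sinks $\tau,\tau'$. Two *lock paths* of $h'$ edges, numbered $0$ and $1$, start at $\sigma$ and are otherwise disjoint. For $b\in\{0,1\}$, add edges

- from the end of lock path $b$ to the start of core $b$;
- from the end of lock path $b$ to $\tau'$;
- from the end of core $b$ to $\tau$.

Two *blockers* travel from $\sigma$ to $\tau$, and two *partners* travel from $\sigma$ to $\tau'$. The whole network will be acyclic, so a path that leaves through the exit cannot return. Each of these four players therefore has exactly two paths.

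In setting $s$, the partners use lock path $s$, and the blockers use lock path $1-s$ and core $1-s$. We call branch $s$ *open* and the other branch *blocked*.

**The network.** Let $V_1,V_2$ be the sides of the bipartite graph $G$. Take a grid with $2|V_1|$ rows and $2|V_2|$ columns, directed rightwards and downwards. Each $u\in V_1$ owns two consecutive rows, and each $u\in V_2$ owns two consecutive columns. Call them, in order, the *lines* $(u,0)$ and $(u,1)$.

Main player $u$ has a private source and sink, connected as follows.

- Her source is joined to the start of line $(u,0)$ by a series of $L'/2$ switches, and to the start of line $(u,1)$ by one edge.
- The end of line $(u,0)$ is joined to her sink by one edge, and the end of line $(u,1)$ is joined to it by a series of $L'/2$ switches.

These two *terminal series* contain the $L'$ switches of vertex $u$.

For each edge $uv$ with $u\in V_1$, consider the two grid vertices where line $(u,1)$ crosses lines $(v,0)$ and $(v,1)$. Replace each by a series of $L/2$ switches, with incoming edges attached to the first entry and outgoing edges to the last exit. These are the $L$ switches of edge $uv$.

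The network is acyclic and has $O(k^2)$ edges and players. The value $x_u=b$ means that player $u$ follows line $(u,b)$ and takes only open branches. Call these two paths *canonical*.

**The potential.** Suppose all main players use canonical paths. For a given switch, let $\alpha_b$ and $\beta_b$ be the sums of $\alpha$ and $\beta$ over branch $b$.

By (3), an edge switch adds
$$\pm\beta_s=\pm\beta_0\pm s(\beta_1-\beta_0)$$
to the coefficient of $x_ux_v$. The sign is $+$ on line $(v,1)$ and $-$ on line $(v,0)$. Each sign occurs $L/2$ times, so the means of the terms $\pm\beta_0$ cancel, and these terms sum to a valid $D_{uv}$. The variables $\pm(\beta_1-\beta_0)$ are independent, identically distributed and spread.

Likewise, a vertex switch adds $\pm\alpha_0\pm s(\alpha_1-\alpha_0)$ to the coefficient of $x_u$, and each sign occurs $L'/2$ times. All other contributions to that coefficient come from $O(k)$ ordinary edges and at most $4L$ edge switches. So the potential has the form (1). Fix a calibrating setting.

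**No other move improves.** A path of a main player either stays on one of her lines or passes from line $(u,0)$ to the adjacent line $(u,1)$. So even after one deviation, at most two main players use any switch, and all loads are at most $4$. Three kinds of deviation remain to be excluded.

1. *A blocker or partner deviates.* She exchanges $h'$ lock edges at load $2$ for $h'$ lock edges at load $3$. This costs at least $h'\eta$, and she saves at most $(h+2)B$ elsewhere.

2. *A main player uses one line, but takes a blocked branch.* She meets load at least $3$ on the blocked core, against at most $2$ on the open core. Taking the open branch instead would save at least $h\eta-2B\ge2$. By Lemma 4, her two canonical paths differ in cost by less than $2$. So the deviation is worse than her current path.

3. *A main player passes from line $(u,0)$ to line $(u,1)$.* She then crosses both terminal series. For the one she currently uses, she pays at least as much as now, since open branches are cheapest. For the other she pays at least $\eta L'/2$. The rest of her current path costs $O(k+L)$, so the deviation is worse when $C'$ is large.

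Only moves between canonical paths remain. This completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

We use the rank method of [8], but count bases instead of sequences. The *vector* of a move $x\to y$ is $f(y)-f(x)$, and it is nonzero if the move is improving. In both problems $f$ takes values in $\{0,1\}^m$.

A $j$-dimensional subspace of $\mathbb R^m$ projects injectively onto some $j$ coordinates. Hence each of its translates contains at most $2^j$ points of $\{0,1\}^m$.

Let $r=\lceil\sqrt n\rceil$, and assume $r\ge2$. A *block* is an improving sequence of $2^r$ moves. It visits $2^r+1$ distinct feature vectors, so its move vectors have rank at least $r$. Its *signature* is $(v_1,\dots,v_r)$, where $v_{j+1}$ is its first move vector outside $Y_j=\mathrm{span}(v_1,\dots,v_j)$.

We count the possible signatures without reference to the weights. Fix the first solution $x$ of the block and $v_1,\dots,v_j$. All moves before $v_{j+1}$ have nonzero vectors in $Y_j$.

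- *Max-$d$-SAT.* Choose $j$ clauses onto which $Y_j$ projects injectively. Every earlier move changes the status of one of them, so it flips one of at most $dj$ variables. At most $2^{dj}$ assignments can be reached in this way. This leaves at most $n2^{dj}$ choices for $v_{j+1}$.

- *Congestion games.* The features indicate, for each resource and each $\ell$, whether the load is at least $\ell$. Just before $v_{j+1}$ they lie in $f(x)+Y_j$, so there are at most $2^j$ possible load vectors. The loads and the mover's old and new strategies determine the move vector. This leaves at most $nS^22^j$ choices.

There are $2^{O(n)}=2^{O(r^2)}$ choices of $x$. So there are at most $\Gamma^r$ signatures, where $\Gamma=2^{O(\sqrt n)}$.

For linearly independent integer vectors $v_1,\dots,v_r$ and any $\xi>0$,
$$\Pr\big[w\cdot v_j\in[-\xi,0)\text{ for all }j\big]\le(\phi\xi)^r.$$
To see this, choose a nonsingular $r\times r$ minor, condition on the other weights, and change variables. The determinant of the minor has modulus at least $1$.

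Let $\Lambda$ be the length of the longest improving sequence. Costs lie in $[0,m]$. So if $\Lambda\ge2^rt$ for a positive integer $t$, some block lowers the cost by at most $m/t$. Therefore
$$\Pr[\Lambda\ge2^rt]\le(\Gamma\phi m/t)^r.$$
Summing the minimum of this bound and $1$ over $t$ gives $\mathbb E\Lambda=O(2^r\Gamma\phi m)$. ∎

The count for congestion games also works for Max-Cut with moves of up to three vertices, since the cut edges and the moved set determine the move vector. So the exponent $\sqrt n$ in [14] is tight too.

## 5. Proof of Theorem 3

The isolation lemma [15, 2] says that under random weights the global optimum is well separated from its competitors. It says nothing about the local optima that an algorithm can find. Rounding the weights gives approximate local optima efficiently [16], but these need not be exact. The next lemma finds a well-separated local optimum efficiently.

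### An algorithmic isolation lemma

Let $K\ge2$. For each $i\in[m]$, fix a list of integers
$$a_i(1)<\dots<a_i(K)$$
in $[-H,H]$, where $H$ is an integer and consecutive entries differ by at least $m$. For $J\in[K]^m$, put $a(J)=(a_i(J_i))_{i\in[m]}$.

Call $x$ *safe for $J$* if it is a local optimum for each of the $2m$ weight vectors $a(J)\pm me_i$. The weight vectors for which $x$ is a local optimum form a convex cone. So a safe $x$ is a local optimum on the whole $\ell_1$-ball of radius $m$ about $a(J)$. In particular,
$$x\text{ is a local optimum for every }w'\text{ with }\|w'-a(J)\|_\infty\le1.\tag{4}$$

**Lemma 7.** There is a randomized algorithm that takes the lists and $J$, runs in time $HK\cdot\mathrm{poly}(N,\log H)$, and outputs a solution. If $J$ is uniform on $[K]^m$, the output is safe for $J$ with probability at least $1-4m^2M/K$.

*Proof.* **The walk.** A *step* from $J$ produces a *probe* $b\in\mathbb Z^m$ and a next state $J'$. Choose $(i,s)\in[m]\times\{\pm1\}$ uniformly.

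- If $J_i+s\notin[K]$, put $b=a(J)$ and $J'=J$.
- Otherwise put $b=a(J)+sme_i$ and toss a coin. With probability $m/|a_i(J_i+s)-a_i(J_i)|$ put $J'=J+se_i$, and otherwise put $J'=J$.

In both cases,
$$\mathbb E[a(J')\mid J,i,s]=b.\tag{5}$$

The *reverse* of a step with $J'=J$ is the same step. The reverse of a step with $J'=J+se_i$ is the step from $J'$ that chooses $(i,-s)$ and moves to $J$; its probe is $a(J')-sme_i$. Each step has the same probability as its reverse. Hence the uniform distribution is stationary, and a walk from a uniform state has the same law as its reversal.

**The algorithm.** Put $T=4HK$.

1. Choose $\tau$ uniformly from $\{0,\dots,T-1\}$, and take $\tau$ steps from the input $J$.
2. Reverse this walk, obtaining $J^0,b^0,J^1,\dots,b^{\tau-1},J^\tau=J$.
3. Starting from $x_0$, compute $x_{t+1}=\mathrm{Improve}(b^t,x_t)$ for $t<\tau$.
4. Output $x_\tau$.

**Analysis.** Since the input is uniform, the reversed walk has the law of an ordinary walk from a uniform $J^0$. We may therefore analyse an ordinary walk of $T$ steps, observed at an independent uniform time $\tau$. In this walk, $x_t$ depends only on $J^0$ and the first $t$ steps.

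Define
$$\Phi_t=\mathbb E[a(J^t)\cdot f(x_t)],\qquad p_t=\Pr[x_{t+1}\ne x_t].$$
The solution $x_{t+1}$ does not depend on the coin that decides $J^{t+1}$. Also, an improving move under the integer vector $b^t$ gains at least $1$. So (5) gives
$$\Phi_{t+1}=\mathbb E[b^t\cdot f(x_{t+1})]\le\mathbb E[b^t\cdot f(x_t)]-p_t.$$

Given the history up to $J^t$ and $x_t$, the $i$th coordinate of $b^t-a(J^t)$ has mean
$$\tfrac12\big(\mathbf 1[J^t_i=1]-\mathbf 1[J^t_i=K]\big).$$
Since $J^t$ is uniform and $0\le f_i\le M$, it follows that
$$\Phi_{t+1}\le\Phi_t+\frac{mM}{2K}-p_t.$$
Sum over $t<T$ and use $|\Phi_t|\le mMH$:
$$\frac1T\sum_{t<T}p_t\le\frac{mM}{2K}+\frac{2mMH}{T}=\frac{mM}{K}.\tag{6}$$

Now suppose that $x_t$ is not safe for $J^t$, and that no coordinate of $J^t$ is $1$ or $K$. Then at least one of the $2m$ equally likely probes makes Improve move. Hence
$$\Pr[x_t\text{ is not safe for }J^t]\le2m\,p_t+\frac{2m}K.$$
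By (6), the average of the right side over $t<T$ is at most $4m^2M/K$. ∎

### Placing the input in the lists

The algorithm for Theorem 3 runs in rounds $K=2,4,8,\dots$. In round $K$, put $u_i=\lfloor K^3w_i\rfloor$. We build lists and an index $J$ with $a(J)=u$.

**Case (i): unimodal densities.** Write
$$u_i=mKg_i+m(J_i-1)+\rho_i,\qquad g_i\in\mathbb Z,\quad J_i\in[K],\quad 0\le\rho_i<m,$$
and put $a_i(j)=mKg_i+m(j-1)+\rho_i$.

Divide $\mathbb R$ into cells $[gm/K^2,(g+1)m/K^2)$ for $g\in\mathbb Z$. If every density were constant on each cell, then $J$ would be uniform and independent of the lists.

A unimodal density bounded by $\phi$ has variation at most $2\phi$. Replacing it by its cell averages therefore changes it by at most $2\phi m/K^2$ in $L^1$. Doing this in all $m$ coordinates changes the probability of any event by at most $\phi m^2/K^2$.

**Case (ii): sample access.** We hide the input among fresh samples, as in the replica method of Hartline, Kleinberg and Malekian [12]. For each $i$, draw $K-1$ fresh copies of $w_i$. Multiply these and $w_i$ itself by $K^3$, round down, and sort to form the $i$th list. Let $J_i$ be the position of $u_i$.

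Abandon the round if two entries of some list differ by less than $m$. This has probability at most
$$m\binom K2\frac{2\phi m}{K^3}\le\frac{\phi m^2}K.$$
Conditional on any lists that are not abandoned, $J$ is uniform, by exchangeability and the independence of the coordinates.

**Finishing the round.** Run Lemma 7, with $H$ the largest modulus of a list entry, and let $x$ be its output. If $\mathrm{Improve}(w,x)=x$, return $x$. Otherwise go to the next round.

Any returned solution is an exact local optimum. If the weights are nonnegative, so are all list entries and probes, so every call to Improve is legal.

If $x$ is safe for $J$, then by (4) it is a local optimum for $K^3w$, and hence for $w$. So in both cases, round $K$ fails with probability at most
$$\frac{m^2(4M+\phi)}K.$$

Let $K^*$ be the least power of two that is at least $2m^2(4M+\phi)/\delta$. The algorithm halts by round $K^*$ with probability at least $1-\delta/2$.

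The rounds up to $K^*$ involve at most $2mK^*$ weights and samples. By Markov's inequality, all of them have modulus at most $4mK^*/\delta$ with probability at least $1-\delta/2$. On this event, $K$ and $H$ are polynomial in $m,M,\phi$ and $1/\delta$ in each of these rounds. The total time is then $\mathrm{poly}(N,\phi,1/\delta)$. ∎

## 6. Scope of the results

The initial solution in Theorem 1 depends on the weights. This matches the upper bounds in [5, 8, 11], which hold for all initial solutions. I do not know whether every pivot rule can be made slow from a start chosen before the noise.

Theorem 3 is a tail bound, and does not bound the expected time. For arbitrary bounded densities it uses sample access. Its algorithm may make moves that are not improving for the input weights, so it does not decide whether FLIP itself is smoothed polynomial for Max-Cut.
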